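\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\md}{\mathsf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\LE}{\operatorname{LE}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
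\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm d}

\title[Scaling limit of the three-dimensional arboreal gas]
{Scaling limit of the infinite tree\\ in the three-dimensional arboreal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The arboreal gas is the random spanning forest with weight $\beta$ per edge. On $\Z^3$ it has exactly one infinite tree when $\beta$ is large, and Bauerschmidt, Crawford and Helmuth asked whether the model has a scaling limit. We prove that the subtrees spanned by finitely many typical vertices and infinity converge in the Hausdorff topology, with the same limit as for the uniform spanning tree. In particular, the path to infinity converges to the scaling limit of three-dimensional loop-erased random walk. The proof extends the Green function test of Cai and Cai--Li--Shiraishi from random compact sets to random Green operators. In this form the test requires no hittability estimate.
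\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection*{Background and motivation}
The arboreal gas on a finite graph gives each spanning forest $F$ a probability proportional to $\beta^{|F|}$. It is Bernoulli percolation conditioned to have no cycle, and it is the $q\to0$ limit of the random-cluster model. As $\beta\to\infty$ it becomes the uniform spanning tree (UST). At finite $\beta$, the determinantal formulas and Wilson's algorithm of the UST are lost.

Bauerschmidt--Crawford--Helmuth--Swan \cite{BCHS} showed that there is no infinite tree on $\Z^2$. Bauerschmidt--Crawford--Helmuth \cite{BCH} proved by renormalization that infinite trees exist in dimensions $d\ge3$ when $\beta$ is large. Halberstam--Hutchcroft \cite{HH} then proved that the infinite tree is unique and one-ended for $d=3,4$. These results leave its shape undetermined. In \cite[Section~1.4]{BCH} it is asked whether scaling limits can be constructed, as they have been for spanning trees.

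In three dimensions the natural candidate is the limit of the UST, whose branches are loop-erased random walks (LERW). Kozma \cite{Kozma} constructed the scaling limit of LERW, Li--Shiraishi \cite{LS} obtained it in the natural parametrization, and Angel--Croydon--Hernandez-Torres--Shiraishi \cite{ACHS} treated the tree along dyadic scales. By \cite{HH}, the infinite tree of the arboreal gas is the wired spanning forest of the graph induced on its own vertex set $I$. However, $I$ is a nonlocal function of a forest with polynomially decaying correlations. As \cite{HH} points out, high density alone does not make such a graph resemble $\Z^3$. Kozma's comparison of graphs requires quantitative estimates at all scales, and the universality theorem of Yadin--Yehudayoff \cite{YY} requires planarity.

A different route starts from the observation of Sapozhnikov--Shiraishi \cite{SS} that adding a loop soup to the limit of LERW recovers Brownian motion. Cai \cite{Cai} introduced a Green function test showing that this recovery property determines the law of the limit, and Cai--Li--Shiraishi \cite{CLS} carried it out on $\Z^3$. Random probes turn the recovery identity into all mixed moments of the Green function of the complement. The passage to the limit in \cite{CLS} rests on strong hittability estimates, which we do not have on $I$.

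We apply the test to the limiting Green operator itself, without knowing in advance that it comes from a set. This answers the question of \cite{BCH} in three dimensions, for the measures constructed there on tori.

\subsection*{Main results}
Let $\PP_N$ be the arboreal gas on $\Z^3/L^N\Z^3$. Fix $L$ and $\beta\ge\beta_0$ as in Fact~\ref{f:BCH}, and let $\PP$ be any subsequential weak limit of $\PP_N$. Under $\PP$ there is one infinite tree, and each of its vertices $v$ starts a unique infinite simple path $\gamma_v$.

Let $B_r$ be the ball of radius $r$ about $0$. Choose $v_1,\dots,v_k$ independently and uniformly among the vertices of the infinite tree in $B_n$, and put
\[
 \mathbf T^n_k=\Big(v_j/n,\ \ n^{-1}(\gamma_{v_1}\cup\dots\cup\gamma_{v_j})\cup\{\infty\}\Big)_{j\le k}.
\]
Compact subsets of the sphere $\R^3\cup\{\infty\}$ carry the Hausdorff topology.

\begin{theorem}\label{t:main}
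For every $k\ge1$, $\mathbf T_k^n$ converges in law under $\PP$ as $n\to\infty$. The same holds for the uniform spanning tree of $\Z^3$, and the two limits coincide. In particular the limit depends neither on $\beta$ nor on the choice of $\PP$.
\end{theorem}

\begin{corollary}\label{c:ray}
Conditionally on $0$ belonging to the infinite tree, $n^{-1}\gamma_0\cup\{\infty\}$ converges in law to the scaling limit of the infinite LERW on $\Z^3$.
\end{corollary}

The limit is therefore a simple curve \cite{SS} whose dimension is the LERW growth exponent, a number in $(1,5/3]$ \cite{Shi}.

We next state the result on random graphs that lies behind Theorem~\ref{t:main}. An \emph{ergodic network} is a stationary ergodic random set $I\subset\Z^3$ whose induced subgraph is almost surely nonempty and connected. Its \emph{conductivity matrix} $\mathbf a$ is defined by
\begin{equation}\label{e:a}
 \xi\cdot\mathbf a\xi=\inf_\chi\ \E\sum_{j=1}^3\one_{\{0,e_j\in I\}}\big(\xi_j+\chi(I-e_j)-\chi(I)\big)^2,
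\end{equation}
where $\chi$ ranges over bounded measurable functions. Define $\mathbf T^n_k$ for the wired uniform spanning forest of $I$, with the paths $\gamma_v$ given by Wilson's algorithm rooted at infinity \cite{BLPS}.

\begin{theorem}\label{t:network}
Let $I$ be an ergodic network with $\mathbf a=a\,\mathrm{Id}$ and $a>0$. Then $I$ is transient, and $\mathbf T^n_k$ converges in law to a limit that does not depend on $I$.
\end{theorem}

No mixing, isoperimetric, moment or heat kernel assumption is made. Work on universality of the UST is announced in \cite[Remark~1.6]{CLS}; we do not use it. The only input we take from \cite{Cai,CLS} is the existence of probes, Fact~\ref{f:probe}.

\begin{remark}[Range of $\beta$]
The size of $\beta$ enters only through \eqref{e:IR}. The proof works at any $\beta$ for a torus limit that satisfies this bound and has an infinite tree. We do not prove \eqref{e:IR} throughout the supercritical phase.
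\end{remark}

\begin{remark}[Topology]
Theorem~\ref{t:main} concerns finite subtrees as compact sets. It does not give convergence of the intrinsic metric, or of all branches simultaneously.
\end{remark}

\subsection*{Proof architecture}
The proof has four parts.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=2.4em]
\item \emph{Conductivity.} Cutting an edge of the infinite tree creates a finite tree. This bounds the Green function of $I$ by the two-point function of \cite{BCH} and gives $a>0$ (Section~\ref{s:cond}).
\item \emph{Good vertices.} Positive conductivity alone yields Poincar\'e and Sobolev inequalities on a set of density close to one. On that set, all killed Green functions form a precompact family in $L^2$ (Section~\ref{s:good}).
\item \emph{Recovery.} The walks of Wilson's algorithm spend little time in short erased loops. As a result, a determinantal form of the recovery identity passes to the limit (Section~\ref{s:rec}).
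\item \emph{The test.} Randomly translated probes identify the limiting Green operator, and the operator identifies the limiting set (Sections~\ref{s:test} and~\ref{s:limit}).
\end{enumerate}

\section{Preliminaries}

This section fixes notation, states the results that we quote, and extends the loop kernel of \cite{Cai} to operators.

\subsection{Notation and conventions}
We write $Q(x,r)=x+[-r,r]^3$, and $A^{+\eps}$ for the closed $\eps$-neighbourhood of $A$ within the ambient domain. $\LE$ denotes chronological loop erasure. Constants in $\lesssim$ do not depend on the scale $n$ or on the realization of $I$.

\subsection{The arboreal gas}
We use two results from the literature.

\begin{fact}[{\cite[Theorem~1.1]{BCH}}]\label{f:BCH}
For each large enough $L$ there is $\beta_0$ such that, for $\beta\ge\beta_0$, some $\zeta>0$ satisfies
\begin{equation}\label{e:IR}
 \limsup_{N\to\infty}\big|\PP_N(0\leftrightarrow x)-\zeta\big|\lesssim(1+|x|)^{-1},\qquad x\in\Z^3 .
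\end{equation}
\end{fact}

\begin{fact}[{\cite[Theorems~1.1, 1.3, 1.4 and Corollary~1.2]{HH}}]\label{f:HH}
Under $\PP$ there is almost surely exactly one infinite tree, and it is one-ended. Given its vertex set $I$, it is distributed as the wired uniform spanning forest of the subgraph induced by $I$.
\end{fact}

\subsection{Random walk on an ergodic network}\label{s:walk}
Let $I$ be as in Theorem~\ref{t:network}. Put $\theta=\PP(0\in I)$ and $\PP_0=\PP(\,\cdot\mid0\in I)$. The walk $X$ crosses each edge of $I$ at rate $\theta/(2a)$. Its Dirichlet form is
\[
 \cE(f)=\frac{\theta}{2a}\sum_{\{x,y\}\subset I,\ x\sim y}(f(x)-f(y))^2,
\]
and $\cE(f;Q)$ is the part of this sum over edges in $Q$. We write $p^U_t$ and $g_U$ for the heat kernel and Green function of the walk killed on leaving $U\subset I$.

\begin{fact}[\cite{DFGW}]\label{f:IP}
Under $\PP_0$ the process $I-X_t$ is stationary, reversible and ergodic. The conditional law of $(X_{n^2t}/n)_{t\ge0}$ given $I$ converges in probability to that of standard Brownian motion.
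\end{fact}

Call a random vertex $x_n$ \emph{typical} if the law of $I-x_n$ is within total variation $o(1)$ of a law bounded by a fixed multiple of $\PP_0$. Fact~\ref{f:IP} applies to a walk started from a typical vertex.

The minimization in \eqref{e:a} is an orthogonal projection. Its residual is a stationary, square-integrable, divergence-free flow on the edges of $I$, with mean $\mathbf a\xi$. Since $a>0$, there are such flows $\mathbf j_1,\mathbf j_2,\mathbf j_3$ with means $e_1,e_2,e_3$.

\subsection{Green operators and the loop kernel}
Let $D\supset B_2$ be an open ball about $0$, and let $G$ be the Green operator on $L^2(D)$ of Brownian motion killed on $\partial D$. For compact $A\subset\overline D$ and bounded $V\ge0$, let $G_A$ and $G_V$ be the Green operators with additional killing on $A$, or at rate $V$. Operator inequalities are between quadratic forms unless we call them pointwise.

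For $0\le\Gamma\le G$, define a positive contraction $P_\Gamma$ by $G-\Gamma=G^{1/2}P_\Gamma G^{1/2}$. We abbreviate $G_A,G_V$ to $A,V$ in subscripts and arguments. Then $P_{A^{+\eps}}\downarrow P_A$ as $\eps\downarrow0$, and $P_V=\widetilde V(1+\widetilde V)^{-1}$ with $\widetilde V=G^{1/2}VG^{1/2}$. Set
\[
 H(\Gamma,\Gamma')=\det(1-Y),\qquad Y=P_\Gamma^{1/2}P_{\Gamma'}P_\Gamma^{1/2},
\]
with $H=0$ if $Y$ is not trace class. Fix an orthonormal basis $(f_i)$, and let $H_\ell$ be the principal minor of $1-Y$ on $f_1,\dots,f_\ell$. It is the probability that the determinantal process with kernel $Y$ has no point in $\{1,\dots,\ell\}$. Hence
\begin{equation}\label{e:tail}
 H_\ell\downarrow H,\qquad H\ge H_\ell-\sum_{i>\ell}\langle f_i,Yf_i\rangle .
\end{equation}

Let $m_D(A,C)$ be the Brownian loop measure of the loops in $D$ that meet both $A$ and $C$. The following lemma shows that $H$ extends the kernel $e^{-m_D}$.

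\begin{lemma}\label{l:H}
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=2.4em]
\item $H$ is symmetric. In each argument it is nondecreasing and weakly upper semicontinuous.
\item If $\Gamma'_m\to\Gamma'$ weakly, $\Gamma_m'\ge\Gamma''$ and $H(\Gamma,\Gamma'')>0$, then $H(\Gamma,\Gamma'_m)\to H(\Gamma,\Gamma')$.
\item If $\sqrt V(G-\Gamma)\sqrt V$ is trace class, then
\[
 H(\Gamma,V)=\det\big(1-(1+\sqrt VG\sqrt V)^{-1}\sqrt V(G-\Gamma)\sqrt V\big).
\]
\item $H(A,C)=e^{-m_D(A,C)}>0$ for disjoint compact sets $A\subset\overline D$ and $C\subset D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Symmetry and (c) follow from $\det(1-ZZ^*)=\det(1-Z^*Z)$; for (c) take $Z=P_\Gamma^{1/2}G^{1/2}\sqrt V(1+\sqrt VG\sqrt V)^{-1/2}$. Each $H_\ell$ is monotone and weakly continuous in $\Gamma'$, so \eqref{e:tail} gives the rest of (a), and (b).

For potentials $V,V'$ with disjoint supports, the Feynman--Kac trace formula (see \cite{LeJan}) and (c) show that $-\log H(V,V')$ is the integral of $(1-e^{-\int V})(1-e^{-\int V'})$ against the loop measure. Let $V,V'$ increase to $\infty$ on small open neighbourhoods of $A,C$, using (a). Then shrink the neighbourhoods, using (b). The loop mass is finite because the sets are at positive distance.
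\end{proof}

\subsection{Probes and obstacles}
For distinct $x,y\in D$, write $X_{x,y}(\Gamma)=\Gamma(x,y)/G(x,y)$. The probes below are limits of Cai's entangled multipath LERW on $\Z^3$.

\begin{fact}[{\cite[Proposition~5.1]{CLS}}]\label{f:probe}
For every finite list of pairs $(x_i,y_i)$ of distinct points of $D$, repetitions allowed, there is a random compact $C\subset D$ such that, for every compact $A\subset\overline D$,
\[
 \E\big[\one_{\{C\cap A=\varnothing\}}e^{-m_D(C,A)}\big]=\prod_iX_{x_i,y_i}(G_A).
\]
\end{fact}

We also need the classical approximation of a potential by many small balls.

\begin{fact}[\cite{CM,DM}]\label{f:CM}
For bounded $V\ge0$, the operator $G_V$ is a weak limit of operators $G_A$, where the compact sets $A$ lie in any prescribed neighbourhood of the support of $V$.
\end{fact}

\section{Conductivity of the infinite tree}\label{s:cond}

In this section $I$ is the vertex set of the infinite tree under $\PP$. We check that it satisfies the hypotheses of Theorem~\ref{t:network}.

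The first lemma deduces ergodicity from a Poincar\'e inequality. The inequality belongs to the theory of log-concavity for matroids \cite{ALOV,CCCYZ}. We include a proof by the Bochner method of \cite{BCDP}.

\begin{lemma}\label{l:erg}
The measure $\PP$ is ergodic.
\end{lemma}

\begin{proof}
Work on a finite graph. Let $\mathcal N(F)$ be the set of edges joining two different trees of $F$, and put $\nabla_ef(F)=f(F+e)-f(F)$. For any $h$,
\begin{equation}\label{e:mecke}
 \E\sum_{e\in F}h(F,e)=\beta\,\E\sum_{e\in\mathcal N(F)}h(F+e,e).
\end{equation}
Let $\mathcal Lf(F)=\sum_{e\in F}\nabla_ef(F-e)-\beta\sum_{e\in\mathcal N(F)}\nabla_ef(F)$. By \eqref{e:mecke}, $\E[h\mathcal Lf]=\beta\E\sum_{e\in\mathcal N(F)}\nabla_eh\nabla_ef$. Take $h=\mathcal Lf$, expand $\nabla_e\mathcal Lf$, and use \eqref{e:mecke} again. This gives
\[
 \E(\mathcal Lf)^2=\E[f\mathcal Lf]
 +\beta^2\E\!\!\sum_{\substack{e\in\mathcal N(F)\\ e'\in\mathcal N(F+e)}}\!\!(\nabla_e\nabla_{e'}f)^2
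 +\beta^2\E\!\!\sum_{\substack{e,e'\in\mathcal N(F)\\ e'\notin\mathcal N(F+e)}}\!\!\nabla_ef\,\nabla_{e'}f .
\]
In the last sum, $e$ and $e'$ join the same two trees. It is therefore a sum of squares, one for each pair of trees. So the nonzero eigenvalues of $\mathcal L$ are at least $1$, and
\[
 \operatorname{Var}f\le\beta\,\E\sum_{e\in\mathcal N(F)}(\nabla_ef)^2 .
\]
It follows that the average of a local function over the translations in $Q(0,r)$ has variance $O(r^{-3})$ on all large tori. The bound passes to $\PP$ and proves ergodicity.
\end{proof}

The next proposition converts the two-point estimate \eqref{e:IR} into positive conductivity.

\begin{proposition}\label{p:cond}
The set $I$ is an ergodic network, and $\mathbf a=a\,\mathrm{Id}$ with $a>0$.
\end{proposition}

\begin{proof}
The first assertion follows from Fact~\ref{f:HH} and Lemma~\ref{l:erg}. The law of $I$ is invariant under the symmetries of the cube, so $\mathbf a$ is scalar.

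\emph{Step 1: cutting a tree.}
Let $f$ be finitely supported with $\sum f=0$, and let $\Lambda$ be a box. For a vertex set $J$, let $R^\Lambda_J(f)$ be the supremum over $u$ supported in $\Lambda$ of
\[
 \Big(\sum_{x\in J}f(x)u(x)\Big)^2\Big/\sum_{\{x,y\}\subset J,\ x\sim y}(u(x)-u(y))^2,
\]
with $0/0=0$. Fix $o\notin\Lambda$, and let $J$ be the vertex set of the tree of $o$ on the torus. Then $R_J^\Lambda(f)\le\langle f,\Delta_{J,o}^{-1}f\rangle$, where $\Delta_{J,o}$ is the positive Laplacian of $J$ grounded at $o$. Write $t(J)$ for the number of spanning trees of $J$, and $f(T)=\sum_{x\in T}f(x)$. By the matrix-tree theorem,
\[
 \langle f,\Delta_{J,o}^{-1}f\rangle=\frac1{t(J)}\sum_{(T',T'')}f(T')^2,
\]
where the sum is over spanning forests of $J$ with two trees, and $o\in T''$.

The probability of $J$ is $t(J)\beta^{|J|-1}Z(J^c)/Z$, where $Z$ denotes partition functions. A choice of $(T',T'')$ and of a forest on $J^c$ is a forest on the torus with a marked tree $T'$. It has one edge fewer, and each marked forest arises at most once. Thus
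\begin{equation}\label{e:cut}
 \E_NR^\Lambda_J(f)\le\beta\,\E_N\sum_Tf(T)^2
 =\beta\sum_{x,y}f(x)f(y)\big(\PP_N(x\leftrightarrow y)-\zeta\big).
\end{equation}

\emph{Step 2: infinite volume.}
Couple the forests so that they converge almost surely. The infinite tree is unique, so on $\{o\in I\}$ the sets $J$ and $I$ eventually agree on $\Lambda$ and its neighbours. Fatou's lemma bounds $\E[\one_{\{o\in I\}}R_I^\Lambda(f)]$ by the limit inferior of \eqref{e:cut}. Average over $o$ using the ergodic theorem, and let $\Lambda\uparrow\Z^3$. With $R_I=\sup_\Lambda R_I^\Lambda$, we get from \eqref{e:IR} that
\begin{equation}\label{e:RI}
 \E R_I(f)\lesssim\sum_{x,y}\frac{|f(x)f(y)|}{1+|x-y|}.
\end{equation}

\emph{Step 3: a test function.}
Fix a nonzero $\psi\in C_c^\infty(\R^3)$, and let $f_n$ be $n^2$ times the lattice Laplacian of $\psi(\cdot/n)$. By \eqref{e:RI}, $\E R_I(f_n)\lesssim n^5$.

Suppose that $a=0$. Choose $\chi_i$ for which the expectation in \eqref{e:a}, with $\xi=e_i$, is less than $\eps$. Put
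\[
 u_n(x)=\psi(x/n)+n^{-1}\sum_i\partial_i\psi(x/n)\chi_i(I-x).
\]
By the ergodic theorem, $n^{-3}\sum_If_nu_n\to-\theta\int|\nabla\psi|^2$, while the energy of $u_n$ on $I$ is eventually $O(\eps n)$. As $\eps$ is arbitrary, $n^{-5}R_I(f_n)\to\infty$ almost surely. This contradicts Fatou's lemma.
\end{proof}

\section{Green function estimates at good vertices}\label{s:good}

From now on $I$ is any network as in Theorem~\ref{t:network}. It may contain traps and long corridors, so we prove functional inequalities only on a subset. The first lemma says that a bounded function of small energy is nearly constant.

\begin{lemma}\label{l:liou}
Almost surely the following holds. If $r_m\to\infty$ and $f_m:I\to[0,1]$ satisfy $\cE(f_m;Q(0,3r_m))=o(r_m)$, then
\[
 \min_c\ r_m^{-3}\sum_{x\in I\cap Q(0,r_m)}|f_m(x)-c|\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
We drop the index $m$. Averages are over $z\in Q(0,2r)$. Let $u(z)$ be the value of $f$ at the vertex of $I$ nearest to $z\in\R^3$. Fix $R$, and put
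\[
 \omega(z)=\max\{|f(x)-u(z)|:x\in I\cap Q(z,R+1)\}.
\]
The vertices involved are connected within $Q(z,\ell)$, except for $z$ in a stationary set whose density tends to $0$ as $\ell\to\infty$. Outside that set, $\omega(z)^2\lesssim\ell^3\cE(f;Q(z,\ell))$. Hence the average of $\omega$ tends to $0$.

Regard $\mathbf j_i$ as a divergence-free vector measure on the edges, and interpolate $f$ linearly. Then $\dv(f\mathbf j_i)=\mathbf j_i\cdot\nabla f$. Convolving with a smooth mollifier $\phi_R$ of scale $R$, supported in $Q(0,R)$, gives
\[
 \partial_iu=b_i-\dv w_i,\qquad b_i=\phi_R*(\mathbf j_i\cdot\nabla f),\qquad w_i=\phi_R*(f\mathbf j_i)-ue_i .
\]
By Cauchy--Schwarz and the ergodic theorem, $\int_{Q(0,2r)}|b_i|=o(r^2)$. Also
\[
 |w_i|\le|\phi_R*\mathbf j_i-e_i|+\omega\cdot(\phi_R*|\mathbf j_i|).
\]
The mean square of the second term tends to $0$, since $\omega\le1$ and the other factor is stationary and square integrable. The mean square of the first term converges to a number that tends to $0$ as $R\to\infty$, by the mean ergodic theorem.

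Now let $R\to\infty$ slowly with $m$, and put $\tilde u(z)=u(rz)$ on $Q(0,2)$. Then $\nabla\tilde u$ is the sum of a term that is small in $L^1$ and the divergence of a term that is small in $L^2$. Both are small in $W^{-1,4/3}$, because $W_0^{1,4}\subset L^\infty$. The inequality of Ne\v cas \cite{Necas},
\[
 \min_c\|\tilde u-c\|_{L^{4/3}}\lesssim\|\nabla\tilde u\|_{W^{-1,4/3}},
\]
completes the proof, since $u=f(x)$ on the unit cube centred at $x\in I$.
\end{proof}

Fix a power of two $R_0$ and a number $R_1\ge R_0$. For $f:I\to\R$, let $\md_r(x)$ be the smallest median of $f$ on $I\cap Q(x,r)$, and put
\[
 \delta_r(x)=\big(R_0\,\cE(f;Q(x,3r))/r\big)^{1/2}.
\]
A vertex $x\in I$ is \emph{good} if $I\cap Q(x,R_0)$ is connected within $Q(x,R_1)$ and, for every power of two $r\ge R_0$ and every $f$,
\begin{equation}\label{e:good}
 |I\cap Q(x,r)|\ge\theta r^3,\qquad
 \big|\{y\in I\cap Q(x,r):|f(y)-\md_r(x)|>\delta_r(x)\}\big|\le\theta r^3/100 .
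\end{equation}
Let $\cG$ be the set of good vertices, and put $\rho=\PP_0(0\in\cG)$.

We can make $\rho$ arbitrarily close to $1$. To see this, suppose that the second bound in \eqref{e:good} fails at $0$ for every $R_0$. Consider the two functions $\min\{(\pm(f-\md_r))_+/\delta_r,1\}$, with $\delta_r$ replaced by a small positive number if it vanishes. Each has energy at most $r/R_0$ in $Q(0,3r)$ and vanishes on half of $I\cap Q(0,r)$. One of them equals $1$ at $\theta r^3/200$ of these vertices, which contradicts Lemma~\ref{l:liou}. So \eqref{e:good} holds for large $R_0$, and we then take $R_1$ large. We fix $R_0,R_1$ with $\rho>0$.

Let $\|\cdot\|_\cG$ be the norm of $\ell^2(\cG)$. For $s\ge1$, let $\Pi_s$ average a function over the good vertices in each cube of a grid of side $s$. The next proposition follows by chaining medians, as in \cite{Haj}.

\begin{proposition}\label{p:sob}
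For every $f$, $\|f-\Pi_sf\|_\cG^2\lesssim s^2\cE(f)$. If $f$ has finite support, then for $\lambda>0$,
\begin{equation}\label{e:sob}
 |\{x\in\cG:|f(x)|\ge\lambda\}|\lesssim\lambda^{-6}\cE(f)^3 .
\end{equation}
\end{proposition}

\begin{proof}
Let $r\ge R_0$ be a power of two, and let $x,y$ be good with $y\in Q(x,r)$. By \eqref{e:good}, some vertex of $I\cap Q(y,r)$ is exceptional neither for $(y,r)$ nor for $(x,2r)$. Therefore
\begin{equation}\label{e:chain}
 |\md_r(y)-\md_{2r}(x)|\le\delta_r(y)+\delta_{2r}(x)\lesssim\delta_{4r}(y).
\end{equation}
We also have $|f(x)-\md_{R_0}(x)|^2\lesssim\cE(f;Q(x,R_1))$ and $\|\delta_r\|_\cG^2\lesssim r^2\cE(f)$. Summing \eqref{e:chain} with $x=y$ over scales gives
\begin{equation}\label{e:med}
 \|f-\md_r\|_\cG^2\lesssim r^2\cE(f).
\end{equation}
Take $r\ge s$ of order $s$, and apply \eqref{e:chain} with one fixed good vertex $x$ in each cube. This proves the first claim.

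If $f$ has finite support, then $\md_r(x)=0$ for large $r$. Summing \eqref{e:chain} over larger scales gives $|\md_r(x)|^2\lesssim\cE(f)/r$. Put $t=\cE(f)/\lambda^2$, and choose $r\lesssim1+t$ such that $|\md_r|\le\lambda/2$ on $\cG$. By \eqref{e:med}, the cardinality in \eqref{e:sob} is $O((1+t)^2t)$. It is an integer, so it is $O(t^3)$.
\end{proof}

These inequalities control the Green function from every starting point, good or not.

\begin{corollary}\label{c:green}
Let $x\in U\subset I$, $t\in(0,\infty]$ and $g=\int_0^tp_u^U(x,\cdot)\dd u$. Uniformly in these choices and in finite $A\subset\cG$,
\begin{equation}\label{e:green}
 \sum_{z\in A}g(z)\lesssim|A|^{2/3},\qquad
 \sum_{z\in A}g(z)^2\lesssim|A|^{1/3},\qquad
 \|g-\Pi_sg\|_\cG^2\lesssim s .
\end{equation}
In particular $I$ is transient.
\end{corollary}

\begin{proof}
By taking limits we may assume that $U$ and $t$ are finite. Then
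\[
 \cE(g\wedge\lambda)\le\cE(g\wedge\lambda,g)=\langle g\wedge\lambda,\one_{\{x\}}-p_t^U(x,\cdot)\rangle\le\lambda .
\]
By \eqref{e:sob}, $g\ge\lambda$ at $O(\lambda^{-3})$ good vertices. This gives the first two bounds, and also $\|(g-\lambda)_+\|_\cG^2\lesssim1/\lambda$. Hence $\|g-\Pi_sg\|_\cG^2\lesssim s^2\lambda+1/\lambda$. Take $\lambda=1/s$.
\end{proof}

We now rescale. Give each point of $\cG/n$ the mass $(\rho\theta n^3)^{-1}$. By the ergodic theorem this measure converges vaguely to Lebesgue measure. On any bounded region we can therefore assign to the good vertices $x$ disjoint cells of that volume, lying within $o(1)$ of $x/n$. Functions on $\cG$ are viewed as functions on $\R^3$ that are constant on cells and zero elsewhere. For continuous $V\ge0$ and $U\subset I$, put
\[
 \hat g_U=\theta n\,g_U|_{\cG\times\cG},\qquad
 V^{(n)}(x)=\frac{V(x/n)}{\rho n^2}\one_\cG(x).
\]
The integral operator $\hat g_UV$ then represents the matrix $g_UV^{(n)}$ on $\cG$. Here and below $V$ is read on each cell as $V(x/n)$, which changes it by $o(1)$.

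For a walk from a typical vertex, Fact~\ref{f:IP} and the ergodic theorem give
\begin{equation}\label{e:clock}
 \int_0^{n^2t}V^{(n)}(X_u)\dd u\ \Longrightarrow\ \int_0^tV(W_u)\dd u,
\end{equation}
jointly with the convergence of the path to a Brownian motion $W$. By \eqref{e:green} and Kac's formula, the left side, stopped on leaving $nD$, has bounded second moment uniformly in the starting point.

The last lemma of this section records the resulting convergence in $L^2$.

\begin{lemma}\label{l:L2}
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=2.4em]
\item For any random sets $U_n\subset I\cap nD$, the kernels $\hat g_{U_n}$ are tight in $L^2(\R^3\times\R^3)$.
\item If $O$ is a ball or the interior of a finite union of dyadic cubes, then $\hat g_{I\cap nO}$ converges in $L^2$, in probability, to the Brownian Green function of $O$.
\item If $x_n$ is typical and $x_n/n$ is tight, the difference between $\theta n\int_0^{n^2}p^I_t(x_n,\cdot)\dd t$ and the Brownian occupation density from $x_n/n$ up to time $1$ tends to $0$ in $L^2_{\rm loc}$, in probability.
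\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:green} with $s=\eps n$, these functions are bounded in $L^2$ and lie within $O(\sqrt\eps)$ of their averages over the cubes of a fixed grid. For kernels we use this in each variable. This gives tightness. The weak limits are identified by \eqref{e:clock} and the second moment bound.
\end{proof}

\section{Stability of the recovery identity}\label{s:rec}

In this section we run Wilson's algorithm in $D$ and pass its recovery identity to the limit. The main point is that microscopic loops contribute nothing.

Let $x_1,\dots,x_k$ be independent and uniform in $\cG\cap B_n$. These vertices are typical. Let $X^1,\dots,X^k$ be independent walks started from them. Put $U_0=I\cap nD$, let $\tau^n_j$ be the exit time of $X^j$ from $U_{j-1}$, and set
\[
 U_j=U_{j-1}\setminus\LE(X^j[0,\tau^n_j]),\qquad
 S_j^n=\partial D\cup n^{-1}(U_0\setminus U_j),\qquad
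 \Gamma_j^n=\hat g_{U_j}.
\]

Suppose that the $j$th branch is $(v_0,v_1,\dots)$. The \emph{bubble} at $v_i$ is the part of the walk between its last departure from $v_{i-1}$ (time $0$ if $i=0$) and its last departure from $v_i$. Given $I$ and the branches, the bubbles are independent; see \cite{Law18}. With $U=U_{j-1}\setminus\{v_0,\dots,v_{i-1}\}$, the bubble at $v_i$ satisfies
\begin{equation}\label{e:bubble}
 \E\big[e^{-\int V^{(n)}}\bigm|I,\text{branches}\big]=g_U^V(v_i,v_i)/g_U(v_i,v_i),
\end{equation}
where $g^V_U$ has additional killing at rate $V^{(n)}$. By Cramer's rule the product of these ratios telescopes. We obtain the discrete recovery identity
\begin{equation}\label{e:rec}
 \E\Big[\exp\Big(-\sum_{j\le k}\int_0^{\tau^n_j}V^{(n)}(X^j_t)\dd t\Big)\Bigm|I,\text{branches}\Big]
 =\frac{\det(1+\Gamma_k^nV)}{\det(1+\Gamma_0^nV)}=:H^n_k(V).
\end{equation}

The next lemma says that a walk hits an independent loop erasure at a macroscopic distance from their common starting point. It adapts the exchange argument of Lyons--Peres--Schramm \cite{LPS}.

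\begin{lemma}\label{l:tip}
Let $X,Y$ be independent walks from $0$ under $\PP_0$. For $t,\eta>0$,
\[
 \lim_{\kappa\downarrow0}\limsup_{n\to\infty}
 \PP_0\big(\LE(X[0,tn^2])\cap Y[0,\eta n^2]\subset B_{\kappa n}\big)=0 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: one scale.}
Fix integers $m$ and $M\ge4$. Put $t_j=M^{j-m}(t\wedge\eta)n^2$ for $0\le j\le m$, and let $\cF_j$ be generated by $I$ and both walks up to time $t_j$. For $j<m$, put $r=\sqrt{t_j}$ and $\ell=t_{j+1}-2t_j$.

Let $Z_j$ be the Lebesgue measure of the set of $(u,v)\in[t_j,2t_j]^2$ with $X_u=Y_v\in\cG\cap B_r$. For such a pair, consider the first vertex of $\LE(X[0,u])$ that belongs to $X[u,u+\ell]\cup Y[v,v+\ell]$. Call the pair \emph{successful} if this vertex belongs to $Y[v,v+\ell]$. Let $Z_j'\le Z_j$ be the measure of the successful pairs; it is $\cF_{j+1}$-measurable. The two continuations are exchangeable, so $\E[Z_j'\mid\cF_j]\ge\frac12\E[Z_j\mid\cF_j]$. Hence
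\[
 q_j:=\PP(Z_j'>0\mid\cF_j)\ge\frac{\E[Z_j\mid\cF_j]^2}{4\,\E[Z_j^2\mid\cF_j]}.
\]

Let $g$ and $h$ be the expected occupation times up to time $t_j$ of walks from $X_{t_j}$ and $Y_{t_j}$. With sums over $\cG\cap B_r$, \eqref{e:green} gives
\[
 \E[Z_j^2\mid\cF_j]\le\sum_{z,w}\big(g(z)+g(w)\big)\big(h(z)+h(w)\big)g_I(z,w)^2
 \le2\sum_z\big(g(z)^2+h(z)^2\big)\sum_wg_I(z,w)^2\lesssim r^2 .
\]
On the other hand, $\E[Z_j\mid\cF_j]=\sum_zg(z)h(z)$. By Lemma~\ref{l:L2}(c) at scale $r$, this sum divided by $r$ converges in law. The limit is strictly positive, and its law does not depend on $j,m,M$. So for each $\delta>0$ there is $c_\delta>0$, independent of $j,m,M$, with $\limsup_n\PP(q_j<c_\delta)\le\delta$.

\emph{Step 2: many scales.}
By Markov's inequality, $\sum_jq_j\ge mc_\delta/2$ with probability at least $1-2\delta-o(1)$. The process $\one_{\{Z_0'=\dots=Z'_{j-1}=0\}}e^{q_0+\dots+q_{j-1}}$ is a supermartingale. Therefore
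\[
 \limsup_n\PP(Z'_j=0\text{ for all }j)\le2\delta+e^{-mc_\delta/2}.
\]

For a successful pair, the chosen vertex lies on $\LE(X[0,u+\ell])$. It remains on $\LE(X[0,tn^2])$ if $X[t_{j+1}-t_j,tn^2]$ avoids $X[0,2t_j]$. By Fact~\ref{f:IP} and transience of Brownian motion, this holds for all $j<m$ with high probability when $M$ is large. The vertex also lies on $Y[t_0,\eta n^2]$, which avoids $B_{\kappa n}$ with high probability when $\kappa$ is small. Choose $\delta,m,M,\kappa$ in this order.
\end{proof}

For a bubble, let $b$ be the integral of $1^{(n)}$ along it. The following lemma shows that short bubbles take up little time.

\begin{lemma}\label{l:short}
$\displaystyle\lim_{M\to\infty}\limsup_{n\to\infty}\E\sum_{\rm bubbles}\min(b,1/M)=0$.
\end{lemma}

\begin{proof}
Consider one walk $X=X^j$ with stopping time $\tau$, and measure time in units of $n^2$. Suppose that $t+\eta<\tau$ and that $t>\eps$ lies in a bubble at $v_i$ of duration at most $\eps$. Then $\LE(X[0,t])$ consists of vertices of $X[t-\eps,t]$ and of $v_0,\dots,v_{i-1}$. The latter are not visited during $[t,t+\eta]$. So the event
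\[
 E_t=\big\{\LE(X[0,t])\cap X[t,t+\eta]\subset X[t-\eps,t]\big\}
\]
occurs.

Under $\PP_0$, the reversed past and the future seen from $X_t$ are independent walks in an environment of law $\PP_0$. Given $I$ and the endpoints, erasing loops forwards and backwards gives the same law. Indeed, the bijection of \cite[Lemma~7.2.1]{Law91} preserves the multiset of traversed edges, and hence the weights in continuous time. Lemma~\ref{l:tip} and Fact~\ref{f:IP} now show that $\PP(E_t)\to0$ as $n\to\infty$ and then $\eps\downarrow0$.

On $\{\tau\le T\}$, at most $T/\eps$ bubbles last longer than $\eps$. Thus
\[
 \E\sum\min(b,1/M)\le\frac1\rho\Big(\eps+\eta+\int_\eps^T\PP(E_t)\dd t\Big)+\frac T{\eps M}+\E\Big[\sum b\,;\ \tau>T\Big].
\]
The last term is small for large $T$, by the second moment bound after \eqref{e:clock}. Choose $T,\eta,\eps,M$ in this order.
\end{proof}

Write $\Gamma^q=\Gamma(1+q\Gamma)^{-1}$. Call a pair $(S,\Gamma)$ \emph{admissible} if $S$ is a compact Lebesgue-null set with $\partial D\subset S\subset\overline D$, if $0\le\Gamma\le G$, and if
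\begin{equation}\label{e:adm}
 (G_S)^q\le\Gamma^q\le G^q\quad\text{pointwise almost everywhere, for all }q>0 .
\end{equation}
We can now describe the subsequential limits.

\begin{proposition}\label{p:limit}
Every sequence of scales has a subsequence along which $(x_j/n,S_j^n,\Gamma_j^n)_{j\le k}$, together with the rescaled walks and stopping times, converges in law to some $(\xi_j,S_j,\Gamma_j,W^j,\tau_j)_{j\le k}$. Put $(S_0,\Gamma_0)=(\partial D,G)$. Then:
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=2.4em]
\item $W^j$ is a Brownian motion from $\xi_j$, $S_j\subset S_{j-1}\cup W^j[0,\tau_j]$, and $W^j(\tau_j)\in S_{j-1}$;
\item each $(S_j,\Gamma_j)$ is admissible, and $\E\tr(G-\Gamma_j)<\infty$;
\item for continuous $V\ge0$, $H^n_j(V)\to H(\Gamma_j,V)$ jointly with the above, and
\begin{equation}\label{e:contrec}
 H(\Gamma_k,V)=\E\Big[\exp\Big(-\sum_{j\le k}\int_0^{\tau_j}V(W^j_t)\dd t\Big)\Bigm|(\xi_j,S_j,\Gamma_j)_{j\le k}\Big].
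\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\sigma_n=\tr(\Gamma_0^n-\Gamma_k^n)$. Differentiating \eqref{e:rec} shows that $\sigma_n$ is the conditional mean of $\sum b$, so $\E\sigma_n$ is bounded. By Lemma~\ref{l:L2}(a) and Fact~\ref{f:IP}, we may pass to a subsequence and assume that everything converges almost surely. We include $\sigma_n\to\sigma$ and the countably many kernels of Lemma~\ref{l:L2}(b) for $D$ and for unions of cubes.

Part (a) is inherited from the discrete model, and it shows that $S_j$ is Lebesgue-null. The kernel $(\hat g_U)^q$ is the rescaled Green function with killing rate $q1^{(n)}$. It increases pointwise with $U$. Comparing $U_j$ with $U_0$, and with unions of cubes compactly contained in $D\setminus S_j$, gives \eqref{e:adm}. The form inequalities $0\le\Gamma^n_j\le\Gamma_0^n$ also pass to the limit. Fatou's lemma gives $\nu:=\sigma-\tr(G-\Gamma_k)\ge0$, and (b) follows.

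It suffices to prove (c) for $j=k$. We show that $\nu=0$. Take a constant potential $M$. Then $H_k^n(M)=\det(1-Y_n)$, where
\[
 Y_n=M(1+M\Gamma_0^n)^{-1/2}(\Gamma_0^n-\Gamma_k^n)(1+M\Gamma_0^n)^{-1/2}.
\]
The operators $Y_n$ converge in Hilbert--Schmidt norm to the analogous operator $Y$, and their norms stay away from $1$. So the regularized determinants $\det(1-Y_n)e^{\tr Y_n}$ converge. Moreover $\tr Y_n-M\sigma_n$ is the trace of a product of two convergent Hilbert--Schmidt operators, so $\tr Y_n\to\tr Y+M\nu$. By Lemma~\ref{l:H}(c),
\begin{equation}\label{e:nu}
 -\log H_k^n(M)\longrightarrow-\log H(\Gamma_k,M)+M\nu\ \ge\ M\nu .
\end{equation}

Now condition on $I$ and the branches, and denote conditional expectation by $\E'$. For one bubble, write $\E'e^{-Mb}=(1+y)^{-1}$. By the Dirichlet principle, $1/g_U^M(v,v)$ is a minimum of affine functions of $M$. So by \eqref{e:bubble}, $y$ is concave in $M$, and $y\le M\E'b$. Also $y/(1+y)=\E'[1-e^{-Mb}]\le M\E'\min(b,1/M)$. Hence
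\[
 \log(1+y)\le\frac y{\sqrt{1+y}}\le M\big(\E'b\cdot\E'\min(b,1/M)\big)^{1/2}.
\]
Sum over bubbles and apply Cauchy--Schwarz. With \eqref{e:nu} and Fatou's lemma, this gives
\[
 \E\nu\le\limsup_n\Big(\E\sigma_n\cdot\E\sum\min(b,1/M)\Big)^{1/2}.
\]
Letting $M\to\infty$ and using Lemma~\ref{l:short}, we get $\nu=0$.

The positive operators $\Gamma_0^n-\Gamma_k^n$ thus converge together with their traces, and so they converge in trace norm. Lemma~\ref{l:H}(c) gives $H^n_k(V)\to H(\Gamma_k,V)$. Finally, \eqref{e:rec} and \eqref{e:clock} give \eqref{e:contrec}.
\end{proof}

\section{Characterization by the Green function test}\label{s:test}

We do not know that $\Gamma_k=G_{S_k}$, since a walk on $I$ might pass close to the tree without hitting it. In this section we show that the probes apply to $\Gamma_k$ nevertheless. The first lemma approximates an admissible operator by true obstacles, in the spirit of the relaxed Dirichlet problems of Dal Maso--Mosco \cite{DMM}.

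\begin{lemma}\label{l:approx}
If $(S,\Gamma)$ is admissible, there are compact sets $A_m\subset S^{+1/m}$ with $G_{A_m}\to\Gamma$ weakly. Consequently $\Gamma\ge G_S$. Moreover $\Gamma(x,y)$ is continuous, and $G_{A_m}(x,y)\to\Gamma(x,y)$, at distinct $x,y\in D\setminus S$.
\end{lemma}

\begin{proof}
Let $\cD(u)=\frac12\int|\nabla u|^2$ on $H_0^1(D)$, and put
\[
 \cD^q_\Gamma(u)=q\langle u,u-q\Gamma^qu\rangle=\langle u,(\Gamma+1/q)^{-1}u\rangle .
\]
Then $\cD^q_G\uparrow\cD$ as $q\to\infty$. The kernel $J_q=q^2(G^q-\Gamma^q)$ is nonnegative by \eqref{e:adm}. With $V_q=J_q1$, we have
\begin{equation}\label{e:forms}
 \cD^q_\Gamma(u)=\cD_G^q(u)+\int V_qu^2-R_q(u),\qquad
 R_q(u)=\frac12\iint J_q(x,y)(u(x)-u(y))^2\dd x\dd y .
\end{equation}

By \eqref{e:adm}, $V_q(x)/q$ is at most the probability that Brownian motion from $x$ hits $S$ before an independent exponential time of rate $q$. So $V_q/q\to0$ almost everywhere, and $V_q\to0$ uniformly outside any neighbourhood of $S$. For Lipschitz $u$, Cauchy--Schwarz and $J_q\le q^2G^q$ give $R_q(u)\lesssim\int(V_q/q)^{1/2}\to0$. Since $0\le R_q\le\cD_G^q\le\cD$, it follows that $R_q(u)\to0$ for all $u\in H_0^1(D)$.

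By \eqref{e:forms}, $\cD(u)+\int V_qu^2\ge\cD^q_\Gamma(u)$, and therefore $G_{V_q}\le\Gamma+1/q$. Conversely, take $u=\Gamma f$. Then $\cD_G^q(u)\le\cD^q_\Gamma(u)\le\langle f,\Gamma f\rangle$, so $u\in H_0^1(D)$. By \eqref{e:forms},
\[
 \langle f,G_{V_q}f\rangle\ge2\langle f,u\rangle-\cD(u)-\int V_qu^2\ge\langle f,\Gamma f\rangle-o(1).
\]
Thus $G_{V_q}\to\Gamma$ weakly. This remains true if $V_q$ is set to zero outside a fixed neighbourhood of $S$. Fact~\ref{f:CM} and a diagonal argument give the sets $A_m$.

Finally, $G_{A_m}\ge G_{S^{+1/m}}\uparrow G_S$, and $G-G_{A_m}$ is harmonic in each variable outside $S^{+1/m}$. The remaining claims follow from the mean value property.
\end{proof}

Call a random admissible pair \emph{opaque} if it has the following two properties.
\begin{enumerate}[label=\textnormal{(O\arabic*)},leftmargin=3em]
\item Each fixed point of $D$ is almost surely not in $S$.
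\item For each compact $C\subset D$ and almost every $z$ with $C+z\subset D$, we have $H(\Gamma,C+z)=0$ almost surely on $\{S\cap(C+z)\ne\varnothing\}$.
\end{enumerate}
The next proposition is the Green function test for such pairs. Its moment argument is that of \cite{Cai,CLS}.

\begin{proposition}\label{p:test}
Let $(S,\Gamma)$ be opaque, and let $Z$ be a random variable in a Polish space. Among such triples, the law of $(Z,S,\Gamma)$ is determined by the numbers $\E[\Phi(Z)H(\Gamma,V)]$, for bounded continuous $\Phi$ and continuous $V\ge0$.
\end{proposition}

\begin{proof}
\emph{Step 1: from potentials to compact sets.}
For compact $C\subset D$, put $V_\eps=(\eps-\dist(\cdot,C))_+$ and
\[
 H^+(\Gamma,C)=\lim_{\eps\downarrow0}\lim_{M\to\infty}H(\Gamma,MV_\eps).
\]
We have $P_C\le\lim_MP_{MV_\eps}\le P_{C^{+\eps}}$. By Lemma~\ref{l:H}(a),
\[
 \lim_{\eps\downarrow0}H(\Gamma,C^{+\eps})\le H^+(\Gamma,C)\le H(\Gamma,C).
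\]
If $C\cap S=\varnothing$, then $H(\Gamma,C^{+\eps})\ge H(S,C^{+\eps})>0$ for small $\eps$. In that case Lemma~\ref{l:H}(b) gives $H^+(\Gamma,C)=H(\Gamma,C)$. By (O2), the given numbers therefore determine $\E[\Phi(Z)H(\Gamma,C+z)]$ for almost every $z$ with $C+z\subset D$.

\emph{Step 2: translated probes.}
Fix a list $(x_i,y_i)$, and let $C$ be an independent probe from Fact~\ref{f:probe}. For $|z|\le\eta$, the set $C'=C+z$ is a probe in $D+z$. Put
\[
 h(A,C')=\one_{\{C'\subset D,\ C'\cap A=\varnothing\}}e^{-m_D(A,C')}.
\]
Let $D^\pm$ be the balls whose radii differ from that of $D$ by $\pm2\eta$. Replacing $D+z$ by $D$ changes the loop mass by at most the mass of loops that meet $C$ and lie in $D^+$ but not in $D^-$. This tends to $0$ with $\eta$. It changes Green functions by at most the difference of the Green functions of $D^+$ and $D^-$. Hence, as $\eta\downarrow0$,
\begin{equation}\label{e:shift}
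 \E_C\,h(A,C')=\prod_iX_{x_i+z,y_i+z}(G_A)+o(1),
\end{equation}
uniformly in $A$ and $z$.

\emph{Step 3: mixed moments.}
Fix $(S,\Gamma)$, and take $A_m$ from Lemma~\ref{l:approx}. Suppose that $C'\subset D$. By Lemma~\ref{l:H}(a),(d), $\limsup_mh(A_m,C')\le H(\Gamma,C')$. If also $C'\cap S=\varnothing$, then $h(A_m,C')\to H(\Gamma,C')$ by Lemma~\ref{l:H}(b),(d). For almost every $z$ the translated endpoints avoid $S$. So \eqref{e:shift} and Fatou's lemma give
\[
 \E_C\big[\one_{\{C'\subset D\setminus S\}}H(\Gamma,C')\big]-o(1)
 \le\prod_iX_{x_i+z,y_i+z}(\Gamma)
 \le\E_C\big[\one_{\{C'\subset D\}}H(\Gamma,C')\big]+o(1).
\]
Let $z$ be uniform in $B_\eta$. By (O2) and Fubini's theorem, the two expectations agree almost surely. By (O1) and continuity of $\Gamma$ off $S$,
\[
 \E\Big[\Phi(Z)\prod_iX_{x_i,y_i}(\Gamma)\Big]
 =\lim_{\eta\downarrow0}\E\big[\Phi(Z)\one_{\{C'\subset D\}}H(\Gamma,C')\big].
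\]
The right side is determined by Step~1.

\emph{Step 4: reconstruction.}
The coordinates $X_{x,y}(\Gamma)$ lie in $[0,1]$, so their mixed moments determine their joint law with $Z$. Their values at rational pairs determine $\Gamma$, because $\Gamma$ is continuous off $S$ and the diagonal, and $S$ is null.

Given two candidate laws, choose a countable dense family of closed balls $C\subset D$ for which the conclusion of (O2) holds under both. Almost surely, such a ball meets $S$ if and only if $H(\Gamma,C)=0$. As $S\supset\partial D$, this expresses $S$ as the same measurable function of $\Gamma$ under both laws.
\end{proof}

\section{Construction of the scaling limit}\label{s:limit}

We now verify the hypothesis of the test, identify the limit one branch at a time, and remove the boundary. The following lemma takes the place of a hittability estimate.

\begin{lemma}\label{l:opaque}
The pair $(S_k,\Gamma_k)$ of Proposition~\ref{p:limit} is opaque.
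\end{lemma}

\begin{proof}
Property (O1) follows from Proposition~\ref{p:limit}(a), since points are polar. For (O2), fix a compact $C\subset D$. Let $\mu$ be the hitting distribution of $C$ for Brownian motion in $\R^3$ started from a Gaussian point. It has bounded potential, so it defines a continuous additive functional $\mathsf L$.

We use two standard properties of $\mathsf L$; see \cite[Chapter~5]{FOT}. First, $\mu$ is carried by the set of points from which $\mathsf L$ increases immediately. Hence, from almost every starting point, $\mathsf L_t>0$ for all $t$ after the first visit to $C$. Second, let $V_\eps$ be a mollification of $\mu$ supported in $C^{+\eps}$. Then $V_\eps\to\mu$ in energy. So $\int_0^tV_\eps(W_u)\dd u\to\mathsf L_t$ locally uniformly, in probability, when the starting point has a bounded density.

Let $z$ be independent and uniform in $\{z:C+z\subset D\}$. Write $V_\eps^z=V_\eps(\cdot-z)$, and let $\mathsf L^j$ be the functional $\mathsf L$ of $W^j-z$. On the event $E=\{S_k\cap(C+z)\ne\varnothing\}$, let $j$ be the first index for which $S_j$ meets $C+z$. By Proposition~\ref{p:limit}(a), $W^j$ visits $C+z$ strictly before $\tau_j$. Therefore $\Lambda:=\sum_j\mathsf L^j_{\tau_j}>0$ almost surely on $E$. By \eqref{e:contrec},
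\begin{equation}\label{e:kill}
 \lim_{\eps\downarrow0}\E\big[\one_EH(\Gamma_k,MV^z_\eps)\big]=\E\big[\one_Ee^{-M\Lambda}\big].
\end{equation}

Put $d_\ell=\sum_{i>\ell}(G^{1/2}P_{\Gamma_k}^{1/2}f_i)^2$. Then $\int d_0=\tr(G-\Gamma_k)$, so $\E\int d_\ell\to0$ as $\ell\to\infty$. We have $P_V\le G^{1/2}VG^{1/2}$ and $P_{MV_\eps^z}\le P_{(C+z)^{+\eps}}$. Hence \eqref{e:tail} gives
\[
 H_\ell\big(\Gamma_k,(C+z)^{+\eps}\big)\le H_\ell(\Gamma_k,MV_\eps^z)\le H(\Gamma_k,MV_\eps^z)+M\int V_\eps^zd_\ell .
\]
Since $\int V_\eps\le1$ and $z$ has a bounded density, the last term has mean $O(M\,\E\int d_\ell)$, uniformly in $\eps$. Let $\eps\downarrow0$ and then $\ell\to\infty$. By \eqref{e:kill},
\[
 \E[\one_EH(\Gamma_k,C+z)]\le\E[\one_Ee^{-M\Lambda}],
\]
and the right side tends to $0$ as $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:network}]
Transience was proved in Corollary~\ref{c:green}.

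\emph{Step 1: a bounded domain.}
We show by induction on $k$ that the law of $(\xi_j,S_j,\Gamma_j)_{j\le k}$ depends only on $D$. Put $Z=((\xi_j,S_j,\Gamma_j)_{j<k},\xi_k)$. Its law is known by induction, since $\xi_k$ is independent of the other coordinates and uniform in $B_1$.

By \eqref{e:rec} and the Feynman--Kac formula, the conditional expectation of $H_k^n(V)$ given $I$, the first $k-1$ branches and $x_k$ is
\[
 H^n_{k-1}(V)\cdot\big((1+\Gamma^n_{k-1}V)^{-1}1\big)(x_k).
\]
The function in the second factor converges in $L^2$, and $x_k$ is uniform in $\cG\cap B_n$. Proposition~\ref{p:limit}(c) therefore gives
\[
 \E[\Phi(Z)H(\Gamma_k,V)]
 =\E\Big[\Phi(Z)\,H(\Gamma_{k-1},V)\,\big((1+\Gamma_{k-1}V)^{-1}1\big)(\xi_k)\Big].
\]
The right side depends only on the law of $Z$. Lemma~\ref{l:opaque} and Proposition~\ref{p:test} complete the induction. In particular $(x_j/n,S_j^n)_{j\le k}$ converges along the full sequence. Its limit law $\mathsf U_k^D$ depends neither on $I$ nor on $\cG$.

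\emph{Step 2: no return.}
Fix $r\ge1$ and $\eps>0$, and let $h(x)$ be the probability that the walk from $x$ ever visits $B_{rn}$. It is an increasing limit of finitely supported equilibrium potentials. Comparison with a Lipschitz cutoff shows that these have energy $O(rn)$. By \eqref{e:sob}, $h>\eps$ at $O_{r,\eps}(n^3)$ good vertices. By \eqref{e:green}, the expected time spent at those vertices is $O_{r,\eps}(n^2)$.

By time $Tn^2$, the walk $X^j$ has spent about $\rho Tn^2$ in $\cG$. For large $T$ it has therefore visited $\{h\le\eps\}$ with high probability. For large $r'$, it is unlikely to leave $B_{r'n}$ before time $Tn^2$. The strong Markov property now gives
\begin{equation}\label{e:ret}
 \lim_{r'\to\infty}\limsup_{n\to\infty}\PP\big(X^j\text{ visits }B_{rn}\text{ after leaving }B_{r'n}\big)=0 .
\end{equation}

\emph{Step 3: infinite volume.}
Given $r_0\ge2$, use \eqref{e:ret} to choose $r_0<r_1<\dots<r_{2k}$. We require that, with high probability, no walk visits $B_{r_in}$ after leaving $B_{r_{i+1}n}$. Take any $D$ of radius greater than $r_{2k}$. Run Wilson's algorithm with the same walks twice, once wired outside $nD$ and once rooted at infinity.

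We claim that on this event the two trees agree in $B_{r_in}$ after $j$ branches, where $i=2k-2j$. Suppose that the previous trees agree in $B_{r_{i+2}n}$. If $X^j$ hits them before leaving that ball, the new branches are equal. Otherwise both runs last until the walk leaves that ball, after which it avoids $B_{r_{i+1}n}$. The two loop erasures then agree until they first leave $B_{r_{i+1}n}$. Their later vertices are visited after the walk has left that ball, so they avoid $B_{r_in}$. This proves the claim.

After rescaling and adjoining $\infty$, the two families of sets are thus within spherical Hausdorff distance $O(1/r_0)$. Hence, for starting points in $\cG$, the infinite-volume subtrees converge in law to the limit of $\mathsf U_k^D$ as $D\uparrow\R^3$. Sampling the starting points from $I$ instead changes the law by at most $k(1-\rho)+o(1)$ in total variation. Since $\rho$ can be taken arbitrarily close to $1$, the theorem follows.
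\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} and Corollary~\ref{c:ray}]
By Fact~\ref{f:HH} and Proposition~\ref{p:cond}, Theorem~\ref{t:network} applies to the infinite tree of the arboreal gas. It also applies to $I=\Z^3$, whose wired spanning forest is the UST. This proves Theorem~\ref{t:main}.

By the ergodic theorem, the law of the tree seen from $v_1$ converges in total variation to its law conditioned to contain $0$. Translating $\mathbf T_1^n$ by $-v_1/n$ therefore shows that $n^{-1}\gamma_0\cup\{\infty\}$ has the same limit in both models. For the UST, $\gamma_0$ is the infinite LERW on $\Z^3$.
\end{proof}

\end{document}
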